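\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{fullpage,enumitem,xcolor}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\newcommand{\ark}{\rank_{1/3}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ddth}{\frac{\partial^2}{\partial\theta^2}\Big|_{\theta=0}}

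\title{Quantum Communication and Approximate Rank of\\ Disambiguations of Gap Hamming Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3.5em}

\begin{abstract}
Two players with shared randomness can tell, with $O(1)$ bits of communication, whether their
$n$-bit strings are at Hamming distance at most $n/3$ or at least $2n/3$. We prove that every total
Boolean function extending this promise problem has approximate rank $2^{\Omega(n^{1/3})}$. Every
such function therefore needs $\Omega(n^{1/3})$ qubits of communication, even with unlimited
interaction and shared entanglement. This separates classical randomized communication from
\emph{quantum} pseudo-deterministic communication by $O(1)$ versus $\Omega(n^{1/3})$.

The result follows from an isoperimetric inequality for Boolean matrices of low approximate rank,
whose exponent is sharp up to logarithmic factors.
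\end{abstract}

\section{Introduction}

Fix $\gamma\in(0,1/2)$, and write $\dist(x,y)$ for the number of coordinates in which
$x,y\in\cube$ differ. In the \emph{$\gamma$-Gap Hamming Distance problem}, Alice holds $x$, Bob
holds $y$, and the required output is
\[
  0 \quad\text{if } \dist(x,y)\le\gamma n,
  \qquad\qquad
  1 \quad\text{if } \dist(x,y)\ge(1-\gamma)n.
\]
Sampling a few coordinates solves the problem with $O_\gamma(1)$ bits. A \emph{disambiguation} is a
total function $F\colon\cube\times\cube\to\{0,1\}$ that takes the required values on these two sets
of inputs. Dahiya, G\"o\"os, Harms, Hatami, Hatami, Lovett, and Yuan~\cite{DGH} showed that all
disambiguations have randomized communication complexity $\Omega_\gamma(n^{2/3})$.

We show that disambiguations are hard for a linear-algebraic reason, which applies well beyond
classical protocols. The \emph{approximate rank} $\ark(F)$ is the least rank of a real matrix $M$
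with $|M(x,y)-F(x,y)|\le1/3$ for all $x,y$.

\begin{theorem}\label{thm:main}
For every fixed $\gamma\in(0,1/2)$, every disambiguation $F$ of the $\gamma$-Gap Hamming Distance
problem satisfies
\[
  \ark(F)\ge 2^{\Omega_\gamma(n^{1/3})}.
\]
\end{theorem}

For comparison, when $\gamma=1/3$ the matrix $\dist(x,y)/n$ has rank at most $n+1$ and is within
$1/3$ of the required output on every promised input. To our knowledge, the earlier lower bounds on
the approximate rank of disambiguations were only polynomial in $n$. For instance, a linear bound
follows from the sign-rank bound of Frick, Hosseini, and Vasileuski~\cite{FHV}.
Theorem~\ref{thm:main} is not a formal consequence of~\cite{DGH}, because a total function can have
polynomial approximate rank and still require $n^{\Omega(1)}$ bits of randomized
communication~\cite{CMS}.

\paragraph{Pseudo-deterministic quantum communication.}
A protocol for a search problem is \emph{pseudo-deterministic}~\cite{GG} if every input has one valid
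solution that the protocol returns with probability at least $2/3$. For a promise problem, this
amounts to computing a disambiguation. Classical pseudo-deterministic communication was separated
from randomized communication in~\cite{BHH,GHR,Wat,DGH}, and a linear lower bound for classical
one-way protocols appears in~\cite{CCPV}. Quantum pseudo-determinism has been studied in query
complexity~\cite{AGL}. We are not aware of an earlier superlogarithmic lower bound for interactive
quantum pseudo-deterministic protocols for any promise problem of polylogarithmic randomized cost.

Let $\mathrm{Q}^*(F)$ be the number of qubits that must be exchanged to compute $F$ with error $1/3$,
given an arbitrary shared entangled state. By results of Linial and Shraibman~\cite{LinS} and Lee
and Shraibman~\cite{LeeS}, every nonzero total function $F$ on pairs of $n$-bit strings satisfies
\[
  \log\ark(F)=O\bigl(\mathrm{Q}^*(F)+\log n\bigr).
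\]
Moreover, as observed in~\cite{DGH}, comparing a canonical estimate of $\dist(x,y)$ with $n/2$
yields a disambiguation. If the estimate has additive error $\delta n$, one can take
$\gamma=(1/2-\delta)/2$. Theorem~\ref{thm:main} thus has the following consequence.

\begin{corollary}\label{cor:quantum}
Fix $\gamma,\delta\in(0,1/2)$. The $\gamma$-Gap Hamming Distance problem, and the problem of
estimating $\dist(x,y)$ to within $\delta n$, both have classical public-coin protocols of cost
$O(1)$. Pseudo-deterministic quantum protocols for either problem must exchange $\Omega(n^{1/3})$
qubits, even with shared entanglement.
\end{corollary}

\paragraph{Fourier sparsity.}
The $\gamma$-Gap Majority problem asks whether $z\in\cube$ has at most $\gamma n$ or at least
$(1-\gamma)n$ entries equal to $-1$. Its disambiguations are hard for randomized parity decision
trees~\cite{Gav,DGH}. For any real function $g$, the rank of the matrix $g(x_1y_1,\dots,x_ny_n)$ is
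the number of nonzero Fourier coefficients of $g$. So these disambiguations do not even have sparse
approximations.

\begin{corollary}\label{cor:fourier}
A real function that is pointwise within $1/3$ of a disambiguation of $\gamma$-Gap Majority has
$2^{\Omega_\gamma(n^{1/3})}$ nonzero Fourier coefficients.
\end{corollary}

\paragraph{An isoperimetric inequality.}
Concentration of measure on the cube says that a rectangle containing no pair at distance at most
$\gamma n$ has density $e^{-\Omega_\gamma(n)}$. Rectangles are the Boolean matrices of rank one. Our
main technical result extends this fact to Boolean matrices of low approximate rank. Below, $\E F$
is the fraction of entries of $F$ that equal $1$.

\begin{theorem}\label{thm:density}
For every $\gamma\in(0,1/2)$ there is $c>0$ with the following property. Let
$F\colon\cube\times\cube\to\{0,1\}$ be a nonzero function that vanishes whenever
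$\dist(x,y)\le\gamma n$, and put $d\coloneqq\ln(3\ark(F))$. If $d\le cn^{1/3}$, then
\[
  \E F\le e^{-cn/d}.
\]
\end{theorem}

The exponent $n/d$ cannot be improved by more than a factor of $O(\log^2n)$; see
Proposition~\ref{prop:sharp}. We do not know whether the exponent $1/3$ in Theorem~\ref{thm:main} is
optimal, and we do not improve the bound of~\cite{DGH} for classical protocols.

\paragraph{AI methodology.}
The proofs and the text of this note were produced by an AI model.

\paragraph{Notation.}
We write $\ii=\sqrt{-1}$, use $\|\cdot\|$ for the Euclidean and operator norms, and use $\preceq$ for
the positive semidefinite order. For $\beta\in(-1,1)^n$, let
$\mu_\beta(x)\coloneqq\prod_j(1+\beta_jx_j)/2$ be the product distribution on $\cube$ with mean
$\beta$.

Each player has a Hilbert space $\cH=\bigoplus_{x\in\cube}\mathbb{C}^m$, for some $m\ge1$. An
operator $\omega$ on $\cH$ has $m\times m$ blocks $\omega_{xx'}$. A vector $\psi\in\cH\otimes\cH$ has
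components $\psi_{xy}\in\mathbb{C}^m\otimes\mathbb{C}^m$, and we put
$\psi_x\coloneqq(\psi_{xy})_y$. We identify a function of $x$, of $y$, or of $(x,y)$ with the
operator that multiplies each component by the corresponding value. Alice's operators act on the
first tensor factor and Bob's on the second. The \emph{Schmidt rank} of $\psi$ is the least number
of product vectors that sum to $\psi$.

We use the facts that $\ln$ is operator monotone and operator concave, and that for $B,B'\succ0$,
\begin{equation}\label{eq:log}
  \ln B'-\ln B=\int_0^\infty\bigl((B+u)^{-1}-(B'+u)^{-1}\bigr)\,du;
\end{equation}
see~\cite[Chapter~V]{Bha}.

\section{Proof overview}

Suppose that $F$ vanishes on close pairs, that $\E F\ge1/2$, and that a matrix $M$ of rank at most
$e^d$ approximates $F$. The strategy introduced by Gavinsky~\cite{Gav}, and developed
in~\cite{GHR,DGH}, keeps a distribution under which $F$ is often $1$ and alternates between two
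moves. One move brings the two inputs closer together. The other recovers the lost expectation of
$F$ by conditioning on a leaf of the protocol. We keep this outline, but both moves have to be
replaced, since $M$ has no leaves.

\begin{enumerate}
\item \emph{Restoring (Lemma~\ref{lem:restore}).} We reweight the distribution by $M(x,y)^2$.
Because $F$ is total, this favours every $1$-input over every $0$-input. It also destroys the
independence of the inputs. We therefore work with distributions
$\nu(x,y)=\|\psi_{xy}\|^2$ and keep track of the Schmidt rank of $\psi$. One reweighting adds at
most $d$ to its logarithm.

\item \emph{Steering (Lemma~\ref{lem:steer}).} We keep both marginals of $\nu$ close in relative
entropy to a single product distribution $\mu_\beta$, starting from $\beta=0$. In one step, many
coordinates of $\beta$ move by about $\pm\theta$, with random signs. Each player follows this
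movement by applying a unitary operator to their own side of $\psi$, which does not affect the
Schmidt rank.
\end{enumerate}

Steps of size $\theta\approx1/d$ will change the expectation of $F$ only a little. After about $d^2$
such steps, most coordinates of $\beta$ are near $\pm1$. The restorations along the way cost about
$d^3$ in total. If $d^3\ll n$, both inputs end up close to the same vertex of the cube, where $F$
vanishes. This is a contradiction.

The difficulty is to find the unitaries. Rotating each coordinate separately does not work, since
$F$ may depend on long parities. We use operators of the form $e^{\ii\theta\ln\omega}$ instead. If
$\omega\succ0$ is suitably stable under the factors of $M$, then this flow changes the expectation
of $F$ slowly (Lemma~\ref{lem:slow}). Stability survives when we remove most of the coherence of
$\omega$ in a random set of coordinates and give what remains a random phase $\pm\ii$. The phase in
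coordinate $j$ then pushes $x_j$ in the chosen direction. The error in this push is bounded by an
increment of $\langle\psi,(\ln\omega)\psi\rangle$ (Lemma~\ref{lem:coordinate}), and these increments
telescope. This construction takes the place of the Marton coupling used in~\cite{DGH}.

The formal proof does not iterate. It picks an extremal distribution and applies the
second-derivative test, so only infinitesimal steps need to be analysed.

Several ingredients have precedents elsewhere. The random motion of $\mu_\beta$ is a form of Eldan's
stochastic localization~\cite{Eld}. Bounding commutators with a logarithm by complex interpolation
goes back to Rochberg and Weiss~\cite{RW}, and related bounds govern entanglement
rates~\cite{VMV}. Averaging over the density of a random set of coordinates is the idea behind the
pinning lemma~\cite{Mon}.

\section{Logarithms of stable operators}\label{sec:logs}

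From now on, $F$ is a nonzero Boolean matrix, $M$ is a real matrix of rank $r=\ark(F)$ that is
entrywise within $1/3$ of $F$, and $d\coloneqq\ln(3r)>1$. Take an $r\times r$ submatrix of $M$ whose
determinant is largest in absolute value, and let $a_1,\dots,a_r$ be the columns of $M$ that meet
it. By Cramer's rule,
\[
  M(x,y)=\sum_{k=1}^r a_k(x)\,b_k(y),
  \qquad\text{where } |a_k(x)|\le\tfrac43 \text{ and } |b_k(y)|\le1.
\]
Call an operator $\omega\succ0$ on $\cH$ \emph{stable for Alice} if
$a_k\omega a_k\preceq4r\,\omega$ for all $k$. Define \emph{stable for Bob} in the same way, using the
functions $b_k$.

\begin{lemma}[Slow variation]\label{lem:slow}
Let $\omega$ be stable for Alice and $\widetilde\omega$ stable for Bob. Let
$K=\pm\ln\omega\otimes\Id\pm\Id\otimes\ln\widetilde\omega$, with any choice of the two signs. Then
every unit vector $\psi\in\cH\otimes\cH$ satisfies
\[
  \left|\ddth\bigl\langle e^{\ii\theta K}\psi,\,F\,e^{\ii\theta K}\psi\bigr\rangle\right|
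  \le10^6d^2.
\]
\end{lemma}

\begin{proof}
View $M$ and $F$ as multiplication operators on $\cH\otimes\cH$. For $z\in\mathbb{C}$, set
$M_z\coloneqq e^{zK}Me^{-zK}$ and $F_z\coloneqq e^{zK}Fe^{-zK}$. The norm of $M_z$ depends only on
$\operatorname{Re}z$, and it is at most $4/3$ when $\operatorname{Re}z=0$.

Stability gives $\|\omega^{-1/2}a_k\omega^{1/2}\|\le2\sqrt r$. Taking adjoints gives the same bound
for $\omega^{1/2}a_k\omega^{-1/2}$, and likewise for Bob. Since $M=\sum_ka_k\otimes b_k$, we get
$\|M_{\pm1/2}\|\le4r^2\le\frac43e^{2d}$. By the three-lines theorem,
\[
  \|M_z\|\le\tfrac43\,e^{4d|\operatorname{Re}z|}
  \qquad\text{for } |\operatorname{Re}z|\le\tfrac12.
\]
In particular, $\|M_z-M\|\le6$ on the disc $|z|\le1/(4d)$. The Schwarz lemma then gives
$\|M_z-M\|\le1/12$ on the disc $|z|\le1/(288d)$.

The eigenvalues of the operator $M$ are the entries $M(x,y)$. They lie in $[2/3,4/3]$ where $F=1$
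and in $[-1/3,1/3]$ where $F=0$. So $F$ is the spectral projection of $M$ for the interior of the
circle $|w-1|=1/2$, and
\[
  F_z=\frac1{2\pi\ii}\oint_{|w-1|=1/2}(w-M_z)^{-1}\,dw.
\]
On this circle $\|(w-M)^{-1}\|\le6$. Hence, for $|z|\le1/(288d)$, we have $\|(w-M_z)^{-1}\|\le12$
and $\|F_z\|\le6$. By Cauchy's estimate, the second derivative of $F_z$ at $0$ has norm at most
$12(288d)^2<10^6d^2$. The function in the statement equals $\langle\psi,F_{-\ii\theta}\psi\rangle$.
\end{proof}

Next we describe how to modify an operator so that its logarithm moves one coordinate. Fix
$\beta\in(-1,1)^n$ and $\eps\in(0,1]$. For $j\in[n]$, split an operator $\omega$ on $\cH$ into four
parts according to the sign of the $j$th coordinate, and define
\[
  \omega=\begin{pmatrix}\omega_{++}&\omega_{+-}\\ \omega_{-+}&\omega_{--}\end{pmatrix},
  \qquad
  \Delta_j\omega\coloneqq
  \begin{pmatrix}\frac{2\omega_{++}}{1+\beta_j}&0\\ 0&\frac{2\omega_{--}}{1-\beta_j}\end{pmatrix},
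  \qquad
  \Gamma_j\omega\coloneqq
  \begin{pmatrix}0&-\ii\,\omega_{+-}\\ \ii\,\omega_{-+}&0\end{pmatrix}.
\]
Let $\cS_j^0$ be the identity map, and let
\[
  \cS_j^{\pm1}\coloneqq(1+\eps)(\Delta_j\pm\eps\Gamma_j).
\]
Each of these maps multiplies every block $\omega_{xx'}$ by a scalar, so they all commute.

By the Schur product theorem, multiplying the four parts by the entries of a positive semidefinite
$2\times2$ matrix preserves positive semidefiniteness. This applies to $\Delta_j-\cS_j^0$, whose
matrix has positive diagonal and determinant $0$. It also applies to $\frac12\Delta_j\pm\Gamma_j$,
whose matrix has positive diagonal and determinant $(1-\beta_j^2)^{-1}-1\ge0$. Thus, for every
$\omega\succeq0$,
\begin{equation}\label{eq:order}
  \pm\Gamma_j\omega\preceq\tfrac12\Delta_j\omega
  \qquad\text{and}\qquad
  \omega\preceq\Delta_j\omega\preceq\cS_j^{\pm1}\omega\preceq e^{2\eps}\Delta_j\omega.
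\end{equation}
Here we used $(1+\eps)(1-\eps/2)\ge1$ and $(1+\eps)(1+\eps/2)\le e^{2\eps}$.

\begin{lemma}[Moving one coordinate]\label{lem:coordinate}
Let $\omega\succ0$ be an operator on Alice's space, and put $L^t\coloneqq\ln(\cS_j^t\omega)$ for
$t\in\{-1,0,1\}$. Let $X_j$ denote multiplication by $x_j$. Then every unit vector
$\psi\in\cH\otimes\cH$ satisfies
\[
  \Bigl\|\Bigl(\frac{\ii}{\eps}\bigl(L^{1}-L^{-1}\bigr)-(X_j-\beta_j)\Bigr)\psi\Bigr\|^2
  \le8\Bigl\langle\psi,\Bigl(\frac{L^{1}+L^{-1}}2-L^0\Bigr)\psi\Bigr\rangle+\eps.
\]
\end{lemma}

\begin{proof}
Let $B\coloneqq\Delta_j\omega$, which is positive definite and commutes with $X_j$. For Hermitian $Y$
and $k\ge1$, define
\[
  C_k(Y)\coloneqq\int_0^\infty(B+u)^{-1}\bigl(Y(B+u)^{-1}\bigr)^k\,du.
\]
The map $C_1$ is the derivative of $\ln$ at $B$. It is linear and order preserving, satisfies
$C_1(B)=\Id$, and, extended linearly to all operators, commutes with multiplication by $X_j$.

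\paragraph{Linearization.}
Put $T\coloneqq B^{-1/2}YB^{-1/2}$, $Z_u\coloneqq B^{1/2}(B+u)^{-1}$, and
$V_u\coloneqq B(B+u)^{-1}$. The integrand above equals $Z_u\,[T(V_uT)^{k-1}]\,Z_u$. The bracket is
Hermitian of norm at most $\|T\|^k$, and $\int_0^\infty Z_u^2\,du=\Id$. Hence
$\|C_k(Y)\|\le\|T\|^k$. When $\|T\|<1$, expanding \eqref{eq:log} gives
\[
  \ln(B+Y)=\ln B+\sum_{k\ge1}(-1)^{k-1}C_k(Y).
\]
For $Y=\pm\eps\Gamma_j\omega$ we have $\|T\|\le\eps/2$ by \eqref{eq:order}. Subtracting the two
expansions cancels the even terms, so
\begin{equation}\label{eq:linearize}
  \bigl\|L^{1}-L^{-1}-2\eps\,C_1(\Gamma_j\omega)\bigr\|
  \le2\sum_{k\ge3}(\eps/2)^k\le\eps^3/2.
\end{equation}

\paragraph{The linear term.}
Let $N\coloneqq C_1(B-\omega)$. Since $0\preceq B-\omega\preceq B$, we have $0\preceq N\preceq\Id$.
The off-diagonal part of $\omega$ is $\omega-\frac12(1+\beta_jX_j)B$, and $\ii\Gamma_j\omega$ is
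$X_j$ times this part. Therefore
\[
  2\ii\,C_1(\Gamma_j\omega)
  =2X_j\Bigl(\Id-N-\frac{1+\beta_jX_j}2\Bigr)
  =(X_j-\beta_j)-2X_jN.
\]
By \eqref{eq:linearize}, the left side of the claimed inequality is at most
\[
  \bigl(2\|N\psi\|+\eps^2/2\bigr)^2\le8\|N\psi\|^2+\eps^4/2\le8\langle\psi,N\psi\rangle+\eps.
\]
Finally, operator concavity gives $L^0\preceq\ln B+C_1(\omega-B)=\ln B-N$. Operator monotonicity and
\eqref{eq:order} give $\ln B\preceq L^{\pm1}$. So $N\preceq L^{\pm1}-L^0$, which finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:density}}

In this section, $F$ vanishes on all pairs at distance at most $\gamma n$. We fix the constants
\[
  C\coloneqq12800/\gamma^3
  \qquad\text{and}\qquad
  \eps\coloneqq\gamma^2e^{-C}/1000,
\]
and assume that $n\ge n_0$ for a sufficiently large $n_0=n_0(\gamma)$.

For a distribution $\nu$ on $\cube\times\cube$, let $\prk(\nu)$ be the least Schmidt rank of a vector
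$\psi\in\cH\otimes\cH$ with $\|\psi_{xy}\|^2=\nu(x,y)$ for all $x,y$, where $m$ is arbitrary. (This is
the positive semidefinite rank of $\nu$~\cite{JSWZ}, though we will not need that.) It has the
following properties.

\begin{enumerate}[label=(P\arabic*)]
\item\label{p:range} Product distributions have $\prk=1$, and always $\prk(\nu)\le2^n$. For both
claims, take $m=1$ and $\psi=\sqrt\nu$.

\item\label{p:weight} If $\nu'$ is proportional to $G(x,y)^2\nu(x,y)$ for a real matrix $G$, then
$\prk(\nu')\le\rank(G)\prk(\nu)$. To see this, multiply each $\psi_{xy}$ by $G(x,y)$ and normalize.

\item\label{p:closed} If $\prk(\nu)\le R$, one can take $m=R$. Indeed, if
$\psi=\sum_{k\le R}u_k\otimes v_k$, then for each $x$ the $x$-components of the $u_k$ span a space of
dimension at most $R$, and similarly for Bob. The unit vectors of Schmidt rank at most $R$ in a fixed
space form a compact set, so $\prk$ is lower semicontinuous.
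\end{enumerate}

We measure the deviation of a marginal from a reference distribution $\mu$ by a softened version of
the min-entropy deficit. For $s\ge1$, let
\[
  D_s(p\,\|\,\mu)\coloneqq\sum_xp(x)\ln\Bigl(1+\frac{p(x)}{s\mu(x)}\Bigr).
\]
This quantity is positive, it is at most $\ln2$ if $p\le s\mu$ pointwise, and
\begin{equation}\label{eq:kl}
  \KL(p\,\|\,\mu)\le D_1(p\,\|\,\mu)\le\ln s+D_s(p\,\|\,\mu).
\end{equation}

Write $\err(\nu)\coloneqq\Pr_\nu[F=0]$. A \emph{configuration} is a triple $(\nu,\beta,s)$ with
$\err(\nu)\le1/2$, $s\ge1$, and $|\beta_j|\le1-\gamma/4$ for all $j$. If $p$ and $q$ are the marginals
of $\nu$, the \emph{cost} of the configuration is
\begin{equation}\label{eq:cost}
  J(\nu,\beta,s)\coloneqq
  \ln\prk(\nu)+\ln s+4D_s(p\,\|\,\mu_\beta)+4D_s(q\,\|\,\mu_\beta)+60d\cdot\err(\nu).
\end{equation}
All five terms are nonnegative.

\begin{lemma}[Steering]\label{lem:steer}
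Let $(\nu,\beta,s)$ be a configuration of cost $J$, and let $I\subseteq[n]$. There is a random vector
$\tau\in\{-1,0,1\}^n$ that vanishes outside $I$ and has $\Pr[\tau_j\ne0]\ge1/2$ for all $j\in I$, and
for each value of $\tau$ a smooth curve of distributions $\nu_\theta$ with $\nu_0=\nu$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\prk(\nu_\theta)\le\prk(\nu)$ for all $\theta$;
\item $\displaystyle\ddth\err(\nu_\theta)\le10^6d^2/\eps^2$;
\item if $p_\theta,q_\theta$ are the marginals of $\nu_\theta$ and
$\beta_j(\theta)\coloneqq\beta_j+\theta\tau_j(1-\beta_j^2)$, then
\[
  \E_\tau\,\ddth\Bigl(D_s(p_\theta\,\|\,\mu_{\beta(\theta)})+D_s(q_\theta\,\|\,\mu_{\beta(\theta)})\Bigr)
  \le32J+83\eps n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu\coloneqq\mu_\beta$, so that $\mu(x)\ge(\gamma/8)^n$. By \ref{p:range} and \ref{p:closed}, we
may choose a vector $\psi$ for $\nu$ with Schmidt rank $m=\prk(\nu)\le2^n$. Let $\sigma$ be the
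reduced density operator of $\psi$ on Alice's space. It has rank $m$, and $\tr\sigma_{xx}=p(x)$. We
describe Alice's construction. Bob's is symmetric, and we mark his objects with a tilde.

\paragraph{A family of stable operators.}
Put $f(u)\coloneqq u\ln(1+u)$ and $\ell(x)\coloneqq f'\bigl(p(x)/(s\mu(x))\bigr)$. Then
$0\le\ell(x)\le1+\ln(1+1/\mu(x))<n^2$. Partition the cube into at most $n^6$ \emph{classes} according
to the value of $\lfloor n^4\ell(x)\rfloor$, and let $P_1,P_2,\dots$ be their indicator functions,
viewed as projections on $\cH$. Define
\[
  \omega^\circ\coloneqq\sum_hP_h\sigma P_h+\frac{\mu}{m},
  \qquad
  \cN(Y)\coloneqq\frac1{4r}\sum_{k=1}^ra_kYa_k,
  \qquad
  \omega\coloneqq\sum_{t\ge0}\cN^t(\omega^\circ).
\]
The map $\cN$ multiplies each block by a scalar of absolute value at most $4/9$. So the series
converges, and $\tr\omega_{xx}\le2(p(x)+\mu(x))$. Moreover, $\omega\succeq\omega^\circ\succ0$ and
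$\cN(\omega)=\omega-\omega^\circ\preceq\omega$, so $\omega$ is stable for Alice.

For $\tau\in\{-1,0,1\}^n$, let
\[
  \omega_\tau\coloneqq\cS_1^{\tau_1}\cdots\cS_n^{\tau_n}\,\omega
  \qquad\text{and}\qquad
  L_\tau\coloneqq\ln\omega_\tau.
\]
The maps $\cS_j^t$ preserve order and commute with $Y\mapsto a_kYa_k$, so every $\omega_\tau$ is
stable. The blocks of $\omega_\tau$ between different classes are zero, so $L_\tau$ commutes with
every $P_h$. By \eqref{eq:order},
\begin{equation}\label{eq:sandwich}
  \frac{\sigma}{n^6}+(\gamma/16)^n\,\Id
  \;\preceq\;\omega_\tau
  \;\preceq\;e^{2\eps n}\Delta_1\cdots\Delta_n\omega
  \;\preceq\;2e^{2\eps n}\Bigl(1+\frac p\mu\Bigr).
\end{equation}
The first inequality uses the pinching inequality $\sigma\preceq n^6\sum_hP_h\sigma P_h$. The last
holds because $\Delta_1\cdots\Delta_n\omega$ is block diagonal with blocks $\omega_{xx}/\mu(x)$. In
particular, $\|L_\tau\|=O_\gamma(n)$, so $\|L_\tau\|\le\eps n^2$.

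\paragraph{Choosing the distribution of $\tau$.}
Let $g(\tau)\coloneqq\langle\psi,L_\tau\psi\rangle=\tr(\sigma L_\tau)$. The von Neumann entropy of
$\sigma$ is at most $\ln m$. Taking logarithms in \eqref{eq:sandwich} therefore gives
\[
  -\ln m-6\ln n\;\le\;g(\tau)\;\le\;2\eps n+\ln2+D_1(p\,\|\,\mu).
\]
By \eqref{eq:kl} and \eqref{eq:cost}, the values of $g+\widetilde g$ lie in an interval of length at
most $2J+4\eps n+2\ln(2n^6)\le2J+5\eps n$.

For $\lambda\in[0,1]$, sample $\tau$ as follows. Outside $I$ it is zero. Independently for each
$j\in I$, the entry $\tau_j$ is $0$ with probability $1-\lambda$ and a uniform sign otherwise. Write
$\tau^{j\to t}$ for $\tau$ with its $j$th entry set to $t$, and put
\[
  \delta_j(\tau)\coloneqq\frac{g(\tau^{j\to1})+g(\tau^{j\to-1})}2-g(\tau^{j\to0}).
\]
Then $\frac{\partial}{\partial\lambda}\E g(\tau)=\sum_{j\in I}\E\delta_j(\tau)$. By the mean value
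theorem, some $\lambda\in[1/2,1]$ satisfies
\begin{equation}\label{eq:telescope}
  \sum_{j\in I}\E\bigl[\delta_j(\tau)+\widetilde\delta_j(\tau)\bigr]\le4J+10\eps n.
\end{equation}
Fix this $\lambda$. The two players use the same $\tau$.

\paragraph{The curve.}
For $\kappa\in\{\pm1\}$, define the unitary operators
$U_\kappa\coloneqq\exp(\ii\kappa\theta L_{\kappa\tau}/\eps)$ and
$\widetilde U_\kappa\coloneqq\exp(\ii\kappa\theta\widetilde L_{\kappa\tau}/\eps)$. Let
\[
  \nu_\theta(x,y)\coloneqq\frac14\sum_{\kappa,\kappa'\in\{\pm1\}}
  \bigl\|\bigl((U_\kappa\otimes\widetilde U_{\kappa'})\psi\bigr)_{xy}\bigr\|^2.
\]
A vector for $\nu_\theta$ is obtained from $\psi$ by applying the linear isometry
$u\mapsto(U_1u,U_{-1}u)/\sqrt2$ on Alice's side and its analogue on Bob's side. This doubles the
dimension of each summand of $\cH$ and leaves the Schmidt rank unchanged, which proves~(i). For~(ii),
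apply Lemma~\ref{lem:slow} to each of the four terms, with $\theta/\eps$ in place of $\theta$.

\paragraph{The marginals follow the reference.}
Let $S_\tau(x)\coloneqq\sum_j\tau_j(x_j-\beta_j)$, and set
\[
  v(\tau)\coloneqq\Bigl(\frac{\ii}{\eps}L_\tau-\frac12S_\tau\Bigr)\psi,
  \qquad
  \xi\coloneqq v(\tau)-v(-\tau)=\Bigl(\frac{\ii}{\eps}(L_\tau-L_{-\tau})-S_\tau\Bigr)\psi.
\]
Lemma~\ref{lem:coordinate}, applied to the operator $\omega_{\tau^{j\to0}}$, says that
\[
  \bigl\|v(\tau^{j\to1})-v(\tau^{j\to-1})\bigr\|^2\le8\delta_j(\tau)+\eps.
\]
Condition on the support of $\tau$, so that its nonzero entries are uniform signs. The Poincar\'e
inequality on the cube~\cite[Section~2.3]{OD}, applied to each real coordinate of $v$, gives
\[
  \E\|\xi\|^2\le4\,\E\|v-\E v\|^2
  \le\sum_{j:\,\tau_j\ne0}\E\bigl\|v(\tau^{j\to1})-v(\tau^{j\to-1})\bigr\|^2.
\]
Extend the sum to all $j\in I$, remove the conditioning, and add Bob's inequality. By
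\eqref{eq:telescope},
\begin{equation}\label{eq:tracking}
  \E\bigl[\|\xi\|^2+\|\widetilde\xi\|^2\bigr]\le8(4J+10\eps n)+2\eps n=32J+82\eps n.
\end{equation}

\paragraph{Completing the proof.}
Dots denote derivatives in $\theta$ at $\theta=0$. Bob's unitaries do not affect Alice's marginal, so
$p_\theta(x)=\frac12\sum_\kappa\|(U_\kappa\psi)_x\|^2$. Hence
\[
  \dot p(x)
  =\operatorname{Re}\Bigl\langle\psi_x,\frac{\ii}{\eps}\bigl((L_\tau-L_{-\tau})\psi\bigr)_x\Bigr\rangle
  =S_\tau(x)p(x)+\operatorname{Re}\langle\psi_x,\xi_x\rangle.
\]
Next, let
\[
  w_\theta(x)\coloneqq s\,\mu_{\beta(\theta)}(x)
  =s\,\mu(x)\prod_j\bigl(1+\theta\tau_j(x_j-\beta_j)\bigr),
\]
and write $w\coloneqq w_0$. Then $\dot w=S_\tau w$. Also $\E_\tau\ddot w=0$, because the $\tau_j$ are
independent and have mean zero.

We have $D_s(p_\theta\,\|\,\mu_{\beta(\theta)})=\sum_xw_\theta f(p_\theta/w_\theta)$. With
$u\coloneqq p/w$, its second derivative at $0$ is
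\[
  \sum_x\ell\,\ddot p
  \;+\;\sum_x\bigl(f(u)-uf'(u)\bigr)\ddot w
  \;+\;\sum_xf''(u)\,\frac{(\dot p-u\dot w)^2}{w}.
\]
We bound the three sums in turn.

Since $U_\kappa$ commutes with every $P_h$, the values $\ddot p(x)$ sum to zero over each class. On
each class, $\ell$ varies by less than $n^{-4}$. Also
$\sum_x|\ddot p(x)|\le4\max_\kappa\|L_{\kappa\tau}/\eps\|^2\le4n^4$. So the first sum is at most $4$.

The second sum has expectation zero, since $u$ does not depend on $\tau$.

For the third sum,
$(\dot p-u\dot w)^2=(\operatorname{Re}\langle\psi_x,\xi_x\rangle)^2\le p(x)\|\xi_x\|^2$ and
$uf''(u)=1-(1+u)^{-2}\le1$. So this sum is at most $\|\xi\|^2$.

Adding Bob's terms and using \eqref{eq:tracking}, the expectation in~(iii) is at most
$8+32J+82\eps n\le32J+83\eps n$.
\end{proof}

\begin{lemma}[Restoring]\label{lem:restore}
If $(\nu,\beta,s)$ is a configuration with $\err(\nu)=1/2$, then there is a configuration
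$(\nu',\beta,s')$ of strictly smaller cost.
\end{lemma}

\begin{proof}
Let $\mu\coloneqq\mu_\beta$ and $t\coloneqq4D_s(p\,\|\,\mu)+4D_s(q\,\|\,\mu)>0$. Define
\[
  A\coloneqq\{x:p(x)\le se^t\mu(x)\},
  \qquad
  B\coloneqq\{y:q(y)\le se^t\mu(y)\}.
\]
By Markov's inequality, $p(A^c)+q(B^c)\le1/4$. So the $1$-inputs in $A\times B$ have $\nu$-measure at
least $1/4$.

Let $\nu'$ be proportional to $M(x,y)^2\,\mathbf 1_{A\times B}(x,y)\,\nu(x,y)$. Before normalization,
the $1$-inputs have weight at least $\frac49\cdot\frac14=\frac19$, and the $0$-inputs have weight at
most $\frac19\cdot\frac12=\frac1{18}$. Hence $\err(\nu')\le1/3$ and
$\nu'\le16\cdot\mathbf 1_{A\times B}\,\nu$. Both marginals of $\nu'$ are therefore at most $s'\mu$,
where $s'\coloneqq16se^t$. By \ref{p:weight}, $\prk(\nu')\le r\prk(\nu)$. Altogether,
\[
  J(\nu',\beta,s')-J(\nu,\beta,s)
  \le\ln r+(\ln16+t)+(8\ln2-t)-10d
  =\ln r+12\ln2-10\ln(3r)<0.\qedhere
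\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $c\coloneqq\min\{\eps/200,\,n_0^{-1/3}\}$. Since $1<d\le cn^{1/3}$, we have $n\ge n_0$. Put
$\alpha\coloneqq\E F<1$, and assume for contradiction that $\alpha>e^{-cn/d}$.

\paragraph{A cheap configuration.}
Let $k\coloneqq\lceil\ln(1/\alpha)\rceil$, and let $\nu^\circ$ be proportional to $M(x,y)^{2k}$. Since
$\alpha(2/3)^{2k}\ge(1/3)^{2k}$, we have $\err(\nu^\circ)\le1/2$. Pointwise, $\nu^\circ$ is at most
$4^k/\alpha\le16^k$ times the uniform distribution. By \ref{p:range} and \ref{p:weight},
$\prk(\nu^\circ)\le r^k$. So
\[
  J(\nu^\circ,0,16^k)\le k\ln(16r)+8\ln2+30d\le3kd+36d\le3cn+39d\le\eps n.
\]

\paragraph{An extremal configuration.}
Choose a configuration $(\nu,\beta,s)$ that minimizes
\[
  \Phi\coloneqq\ln\bigl(J(\nu,\beta,s)+\eps n\bigr)-\frac Cn\sum_{j=1}^n\beta_j^2.
\]
A minimizer exists: $\nu$ and $\beta$ range over compact sets, $\Phi\to\infty$ as $s\to\infty$, and
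$\Phi$ is lower semicontinuous by \ref{p:closed}. Let $J$ be its cost. Comparison with the cheap
configuration gives $\Phi\le\ln(2\eps n)$, and so
\begin{equation}\label{eq:small-cost}
  J\le2\eps n\,e^C=\gamma^2n/500.
\end{equation}
By Lemma~\ref{lem:restore} and minimality, $\err(\nu)<1/2$.

\paragraph{Most coordinates of $\beta$ are extreme.}
Apply Lemma~\ref{lem:steer} with $I\coloneqq\{j:|\beta_j|<1-\gamma/4\}$. For each $\tau$ and all
sufficiently small $|\theta|$, the triple $(\nu_\theta,\beta(\theta),s)$ is a configuration. Let
$J_\tau(\theta)$ be its cost with the term $\ln\prk(\nu_\theta)$ replaced by the constant
$\ln\prk(\nu)$. This function is smooth and satisfies $J_\tau(0)=J$. By part~(i) of the lemma, it is
an upper bound on the true cost. Therefore
\[
  \theta\longmapsto\ln\bigl(J_\tau(\theta)+\eps n\bigr)-\frac Cn\sum_j\beta_j(\theta)^2
\]
has a local minimum at $0$, and its second derivative there is nonnegative. Since
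$(\ln h)''\le h''/h$ for positive $h$, and $1-\beta_j^2\ge\gamma/4$, we obtain
\[
  \frac{\E_\tau J_\tau''(0)}{J+\eps n}
  \ge\frac{2C}n\,\E_\tau\sum_j\tau_j^2(1-\beta_j^2)^2
  \ge\frac{C\gamma^2|I|}{16n}.
\]
On the other hand, $d\le\eps n^{1/3}/200$, so parts~(ii) and~(iii) of the lemma give
\[
  \E_\tau J_\tau''(0)\le4(32J+83\eps n)+\frac{6\cdot10^7d^3}{\eps^2}
  \le128J+340\eps n\le400(J+\eps n).
\]
It follows that $|I|\le6400n/(C\gamma^2)=\gamma n/2$.

\paragraph{The contradiction.}
Let $\mathcal B$ be the set of strings that differ from the sign of $\beta_j$ in more than
$\gamma n/4$ coordinates $j\notin I$. Under $\mu_\beta$, each such coordinate differs with probability
$\gamma/8$. Hoeffding's inequality gives $\mu_\beta(\mathcal B)\le e^{-\gamma^2n/32}$. By data
processing and \eqref{eq:kl},
\[
  p(\mathcal B)\,\frac{\gamma^2n}{32}-\ln2\le\KL(p\,\|\,\mu_\beta)\le J.
\]
So \eqref{eq:small-cost} implies $p(\mathcal B)<1/4$, and in the same way $q(\mathcal B)<1/4$. With
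$\nu$-probability greater than $1/2$, neither input lies in $\mathcal B$. In that case
\[
  \dist(x,y)\le|I|+\frac{\gamma n}4+\frac{\gamma n}4\le\gamma n,
\]
and hence $F(x,y)=0$. This contradicts $\err(\nu)\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F$ is a disambiguation, then so is $1-F(x,-y)$, and their approximate ranks differ by at most
$1$. One of the two has density at least $1/2$. For that function, Theorem~\ref{thm:density} shows
that either $d>cn^{1/3}$ or $d\ge cn/\ln2$.
\end{proof}

\section{Sharpness of Theorem~\ref{thm:density}}

The following example comes from fixing Merlin's message in the protocol of Aaronson and
Wigderson~\cite{AW} for inner products.

\begin{proposition}\label{prop:sharp}
For all $n\ge2$ and $h\in[n]$, there is a Boolean matrix $F$ that vanishes whenever
$\dist(x,y)<n/2$ and satisfies
\[
  \ln(3\ark(F))=O(h\log n)
  \qquad\text{and}\qquad
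  \E F\ge e^{-O((n/h)\log n)}.
\]
\end{proposition}

\begin{proof}
Let $k\coloneqq\lceil n/h\rceil$, and choose a prime $p\in[6n,12n]$. Arrange $x$ in a $k\times h$
table, padded with zeros. Interpolate its columns at the points $1,\dots,k$ by polynomials
$u_1,\dots,u_h$ over $\mathbb F_p$ of degree less than $k$. Define $v_1,\dots,v_h$ from $y$ in the same
way, and put $P_{xy}\coloneqq\sum_{l=1}^hu_lv_l$. Since
$\sum_{t=1}^kP_{xy}(t)\equiv n-2\dist(x,y)\pmod p$, this polynomial determines $\dist(x,y)$.

At least half of all pairs are at distance at least $n/2$, and there are at most $p^{2k-1}$ possible
polynomials. So some polynomial $P$ that encodes a distance of at least $n/2$ arises from at least a
$p^{-2k}$ fraction of all pairs. Let $F(x,y)\coloneqq\mathbf 1[P_{xy}=P]$.

Distinct polynomials of degree at most $2k-2$ agree on fewer than $p/3$ points. Hence the matrix
$\Pr_{t\in\mathbb F_p}[P_{xy}(t)=P(t)]$ is entrywise within $1/3$ of $F$. For each fixed $t$, the event
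depends on $x$ only through $(u_1(t),\dots,u_h(t))$, so this matrix has rank at most $p^{h+1}$.
\end{proof}

\end{document}
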